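\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Fil}{\mathcal{F}}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\CF}{CF}
\DeclareMathOperator{\HF}{HF}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\supp}{supp}
\newcommand{\HFl}{\HF^{\mathrm{loc}}}
\newcommand{\TC}{\widehat{\CF}}
\newcommand{\TF}{\widehat{\HF}}

\begin{document}

\title[Growth of periodic orbits on Calabi--Yau manifolds]{Nearly quadratic growth of periodic orbits on symplectic Calabi--Yau manifolds}
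\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\textbf{Abstract:}
Let $M$ be a closed symplectic manifold whose first Chern class is zero on spheres. We show that every Hamiltonian diffeomorphism of $M$ has at least a constant times $T^2/\log T$ geometrically distinct periodic orbits of period at most $T$. Neither rationality nor non-degeneracy is assumed. The same bound holds on weakly exact manifolds, and on negative monotone manifolds that are weakly monotone. The proof combines the equivariant pair-of-pants product with an estimate for the rotation of $k$-periodic loops by one unit of time: this rotation is homotopic to the identity at a cost in action that does not depend on $k$.

\tableofcontents

\section{Introduction}
\subsection{Main results}

This paper is about the number of periodic orbits in the Conley conjecture. According to the conjecture, on many closed symplectic manifolds every Hamiltonian diffeomorphism has infinitely many periodic orbits. It was proved for weakly non-degenerate maps of symplectically aspherical manifolds in \cite{SZ}, for surfaces of positive genus in \cite{FH}, for tori in \cite{Hi} and for all aspherical manifolds in \cite{Gi}. The Calabi--Yau case $c_1(M)|_{\pi_2(M)}=0$ is due to Ginzburg and G\"urel \cite{GG09} for rational $M$ and to Hein \cite{He} in general. Hein's theorem says that a map with isolated fixed points has orbits of arbitrarily large minimal period. After the further work \cite{GG12,GG19}, the conjecture is known under the condition
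\begin{equation}\tag{N}\label{N}
\text{no class } A\in\pi_2(M) \text{ has both } \omega(A)>0 \text{ and } c_1(A)>0.
\end{equation}

These proofs supply at best one orbit for each large prime period. We obtain linearly many orbits for each large prime. Periodic orbits are always contractible. Two of them are \emph{geometrically distinct} if their initial points lie on different orbits of the map $\varphi$, and the \emph{minimal period} of an orbit is that of its initial point under $\varphi$.

\begin{thm}[Quantitative Conley conjecture]\label{main}
Let $(M^{2n},\omega)$ be a closed symplectic manifold with $c_1(M)|_{\pi_2(M)}=0$ or, more generally, a closed weakly monotone manifold satisfying \eqref{N}. Let $\varphi$ be a Hamiltonian diffeomorphism of $M$ with finitely many one-periodic orbits. Then there are an integer $q\geq1$ and a constant $\delta>0$ such that, for every sufficiently large prime $p$, the map $\varphi$ has at least $\delta p$ geometrically distinct $qp$-periodic orbits whose minimal period is divisible by $p$.
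\end{thm}

Let $P(T)\leq\infty$ be the number of geometrically distinct periodic orbits of period at most $T$.

\begin{cor}\label{growth}
For every Hamiltonian diffeomorphism of a manifold as in Theorem~\ref{main},
\[
\liminf_{T\to\infty}\ \frac{P(T)\log T}{T^2}>0 .
\]
\end{cor}

One orbit for each prime gives only $T/\log T$. Note that we count orbits. The bound $T^2/\log T$ obtained in \cite{BSWX} in the presence of a symplectically degenerate maximum counts periodic points, and for those Theorem~\ref{main} gives $T^3/\log T$. It is asked in \cite{Op} whether $\liminf \log P(T)/\log T\geq2$ on tori and on aspherical manifolds. Corollary~\ref{growth} proves this for a larger class. The class contains K3 surfaces and Calabi--Yau threefolds with arbitrary K\"ahler forms, where the action spectrum is typically dense. It also contains all manifolds with $\omega|_{\pi_2(M)}=0$, and the smooth hypersurfaces of degree at least $2n$ in $\C P^{n+1}$ for $n\geq2$.

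\begin{rmk}
Condition \eqref{N} cannot simply be omitted, since a rotation of $S^2$ may have only two periodic points. Weak monotonicity is an extra assumption only for negative monotone manifolds, and it enters only through the construction of Floer theory in characteristic $p$. We expect that the methods of \cite{BX} remove it, but we do not claim this.
\end{rmk}

The orbits of Theorem~\ref{main} are forced by a single orbit of the following kind.

\begin{definition}
An isolated periodic orbit $y$ is \emph{essential} if its local Floer homology with rational coefficients is non-zero. It is \emph{non-fixed} if $\varphi(y(0))\neq y(0)$.
\end{definition}

In the next two theorems $M$ is as in Theorem~\ref{main}, and $H$ is a one-periodic Hamiltonian generating $\varphi$. We write $\A$ for the action and $\Delta$ for the mean index.

\begin{thm}\label{exist}
Assume that $H$ has finitely many one-periodic orbits. Let $k$ be a sufficiently large prime, and let $m$ be a prime that is sufficiently large in terms of $k$. If $H$ has finitely many $km$-periodic orbits, then it has an essential non-fixed orbit of period $k$ or $km$.
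\end{thm}

This is a homological form of the known Conley conjecture theorems. We give a short proof that needs no normal form for symplectically degenerate maxima. The main step is the following result.

\begin{thm}[Ladder theorem]\label{ladder}
Assume that $H$ has finitely many $q$-periodic orbits and that one of them is essential and non-fixed. Then there are constants $\delta,B>0$ such that, for every odd prime $p\nmid q$, there are capped $qp$-periodic orbits $\bar x_0,\dots,\bar x_L$ with $L+1>\delta p$ and
\[
0<\A(\bar x_{l+1})-\A(\bar x_l)<B,\qquad \Delta(\bar x_l)<\Delta(\bar x_{l+1})\qquad\text{for } 0\leq l<L .
\]
\end{thm}

\begin{proof}[Proof of Theorem~\ref{main}]
We first find $q$ and $\delta>0$ such that there are finitely many $q$-periodic orbits, and at least $\delta p$ geometrically distinct $qp$-periodic orbits for every large prime $p$.

If there are infinitely many $p$-periodic orbits for every large prime $p$, take $q=1$. Otherwise fix a large prime $k$ with finitely many $k$-periodic orbits. If there are infinitely many $kp$-periodic orbits for every large prime $p$, take $q=k$. In the remaining case Theorem~\ref{exist} applies for some $m$, and then Theorem~\ref{ladder} applies with $q=k$ or $q=km$. The orbits $x_l$ are geometrically distinct. Indeed, suppose that $l<l'$ and that $\bar x_l$ is a time shift of $\bar x_{l'}\#A$. Then
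\[
\omega(A)=\A(\bar x_{l'})-\A(\bar x_l)>0,\qquad 2c_1(A)=\Delta(\bar x_{l'})-\Delta(\bar x_l)>0,
\]
which contradicts \eqref{N}.

A $qp$-periodic orbit whose minimal period is prime to $p$ is the $p$th iterate of a $q$-periodic solution. For large $p$ this solution is contractible; see Section~\ref{sec:flows}. The number of such orbits is therefore bounded independently of $p$. We discard them and halve $\delta$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{growth}]
We may assume that $P(1)<\infty$. The orbits given by Theorem~\ref{main} for different primes $p>q$ have different minimal periods. Hence $P(T)\geq\delta\sum_{p_0\leq p\leq T/q}p$ for some $p_0$, and Chebyshev's estimate completes the proof.
\end{proof}

Our strategy for Theorem~\ref{ladder} is modeled on Shelukhin's proof of the Hofer--Zehnder conjecture \cite{Sh}. There the equivariant pair-of-pants product \cite{Se,ShZ} stretches the bars of the Floer barcode by a factor $p$, while semisimplicity of the quantum homology bounds their lengths. No such bound holds on our manifolds. We use instead the loop rotation operator of Polterovich and Shelukhin \cite{PS}, and prove a bound for the part of the homology on which this operator is non-trivial (Proposition~\ref{rotation}). We then apply the bound one degree at a time. This makes action and index increase together, so that \eqref{N} distinguishes the orbits even when they are degenerate and the action spectrum is dense.

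\subsection{The logarithmic factor}

The statement one would like to have is $P(T)\geq \mathrm{const}\cdot T^2$. This is the order given by Poincar\'e--Birkhoff type theorems in dimension two. We have not been able to prove it. The logarithm appears because Smith theory treats one prime at a time. We can remove it along a sequence of values of $T$ under an additional hypothesis. Denote by $\ind(x)$ the fixed point index of $\varphi^d$ at the initial point of an isolated $d$-periodic orbit $x$.

\begin{thm}\label{nolog}
Let $M$ be closed with $c_1(M)|_{\pi_2(M)}=0$. Assume that for some $d$ there are finitely many $d$-periodic orbits, and that for some $s\neq0$ the sum of $\ind(x)$ over those with $\Delta(x)=s$ is non-zero. Then $\limsup_{T\to\infty}P(T)/T^2>0$.
\end{thm}

For example, the sum is non-zero if a non-degenerate $d$-periodic orbit has mean index $s$ and no geometrically distinct $d$-periodic orbit does. The proof is a trace argument in the spirit of \cite{GK,CG}.

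\subsection{Organization of the paper}

Section~\ref{sec:prelim} fixes conventions and states the results we quote. In Section~\ref{sec:rot} we study the loop rotation operator. Theorems \ref{ladder}, \ref{exist} and \ref{nolog} are proved in Sections \ref{sec:ladder}, \ref{sec:exist} and \ref{sec:nolog}, respectively.

\section{Preliminaries}\label{sec:prelim}

\subsection{Manifolds, flows and capped orbits}\label{sec:flows}

From now on $(M^{2n},\omega)$ is closed, connected and weakly monotone, and satisfies \eqref{N}. A subgroup of $\R^2$ that misses the open first quadrant lies in a line. So on $\pi_2(M)$ we have
\[
c_1=0\qquad\text{or}\qquad \omega=\lambda c_1\ \text{ with }\lambda\leq0 .
\]

We follow the sign conventions of \cite{He}. A one-periodic Hamiltonian $H$, regarded as a function on $S^1_k\times M$ with $S^1_k=\R/k\Z$, is written $H^{(k)}$. A $k$-periodic orbit $x$ with a capping disc $v$ has action
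\[
\A(\bar x)=-\int_v\omega+\int_0^kH_t(x(t))\,dt .
\]
Cappings are identified when they differ by a sphere on which $\omega$ and $c_1$ vanish. Action and mean index are homogeneous under iteration, and
\[
\A(\bar x\#A)=\A(\bar x)-\omega(A),\qquad \Delta(\bar x\#A)=\Delta(\bar x)-2c_1(A).
\]
The Conley--Zehnder index $\mu$ equals $n$ at a small non-degenerate maximum, and $|\mu-\Delta|\leq n$.

For fixed $q$, the $q$-periodic solutions of Hamilton's equation, contractible or not, form a compact set. Hence they lie in finitely many free homotopy classes. Let $o_q$ be the product of the orders of those classes that have finite order. If $m$ is prime to $o_q$, then a $q$-periodic solution with contractible $m$th iterate is itself contractible.

A \emph{perturbation} of $H$ is a one-periodic Hamiltonian $K$, $C^\infty$-close to $H$, such that the finitely many iterates $K^{(k)}$ under discussion are non-degenerate. Such $K$ are dense. Fix $k$ and $\eps>0$. By the Arzel\`a--Ascoli theorem, every capped $k$-periodic orbit $\bar z$ of a sufficiently small perturbation is close to a capped $k$-periodic orbit $\bar x$ of $H$, and
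\begin{equation}\label{close}
|\A(\bar z)-\A(\bar x)|<\eps/2,\qquad |\Delta(\bar z)-\Delta(\bar x)|<\eps/2 .
\end{equation}

\subsection{Filtered and local Floer homology}\label{sec:floer}

Let $G$ be a non-degenerate Hamiltonian and $\F$ a field. The group $\CF_j(G)$ consists of the $\F$-linear combinations of capped orbits of index $j$ with finitely many terms above each action level; see \cite{HS,MS}. The action $\A(\xi)$ of a chain is the largest action of an orbit occurring in it, and $\A(0)=-\infty$. A linear map is \emph{filtered} if it does not increase $\A$. The differential $\partial$ is filtered. We write $\HF^{\leq a}(G)$ for the homology of the subcomplex $\{\A\leq a\}$, and $\HF^{(a,b]}(G)$ for that of the quotient $\{\A\leq b\}/\{\A\leq a\}$.

If $c_1=0$ on $\pi_2(M)$, the complex has finite dimension over the Novikov field, which lies in degree zero. In this case $\CF_j(G)=0$ for large $|j|$, and the total homology vanishes for $|j|>n$. If $\omega=\lambda c_1$ with $\lambda\leq0$, then each $\CF_j(G)$ has finite dimension over $\F$, and the actions in degree $j$ are bounded above as $j\to+\infty$.

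The complex depends on \emph{auxiliary data} chosen for transversality. We take these close to one fixed time-independent almost complex structure. Two choices are related by a filtered continuation map, which is unique up to filtered homotopy. It equals the identity plus terms that strictly decrease the action.

Suppose that $H$ has finitely many $k$-periodic orbits. Fix small disjoint tubular neighborhoods of their graphs in $S^1_k\times M$. The following crossing energy bound is a standard consequence of Gromov compactness; see \cite{GG10,ShZ,AL}.

\begin{lemma}\label{crossing}
There is a constant $\hbar=\hbar(H,k)>0$ such that, for all sufficiently small perturbations $K$, every Floer trajectory of $K^{(k)}$ of energy less than $\hbar$ stays in one of these neighborhoods. The same holds for the trajectories that define continuation between auxiliary data.
\end{lemma}

Thus on $\CF(K^{(k)})$ we have $\partial=\partial_0+\partial_1$, where $\partial_1$ decreases the action by at least $\hbar$. The operator $\partial_0$ preserves the span of the capped orbits close to any given $\bar x$, and makes this span a finite-dimensional complex, the \emph{local complex} of $\bar x$. Its homology is the local Floer homology $\HFl(\bar x;\F)$, which is supported in degrees $[\Delta(\bar x)-n,\Delta(\bar x)+n]$. The local complex is defined over $\Z$. Hence an essential orbit has $\HFl(\bar x;\F_p)\neq0$ for every prime $p$.

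\subsection{Products and spectral invariants}\label{sec:spec}

Here the coefficients are rational. Let $G$ and $G^{(m)}$ be non-degenerate. The $m$-fold pair-of-pants product $\CF(G)^{\otimes m}\to\CF(G^{(m)})$ is a filtered chain map of degree $-(m-1)n$. On homology it sends $[M]^{\otimes m}$ to $[M]$, where $[M]\in\HF_n$ is the fundamental class. The only curves of zero energy are the branched covers of trivial cylinders over orbits $z$, and the linearized operator at such a cover is injective; see \cite{Se} and \cite[Section 3]{CGG}. Consequently
\begin{equation}\label{indexineq}
\mu(\bar z^m)\geq m\mu(\bar z)-(m-1)n .
\end{equation}
In case of equality the cover is regular, and $\bar z^m$ occurs with coefficient $\pm1$ in the product of $m$ copies of $\bar z$.

The spectral invariant $c(G)$ is the infimum of the actions of the cycles representing $[M]$. It has the following properties; see \cite{MS,U1,U2}.
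\begin{itemize}
\item[(S1)] It extends to all Hamiltonians as a $C^0$-Lipschitz function, and $c(G+a)=c(G)+a$ for a constant $a$ and one-periodic $G$.
\item[(S2)] It depends only on the element of $\widetilde{\mathrm{Ham}}(M)\times\R$ given by the flow and the mean value of $G$. On this group it is subadditive and conjugation invariant.
\item[(S3)] If $G$ is non-degenerate, then $c(G)$ is the action of a capped orbit.
\item[(S4)] It is bounded above on the Hamiltonians supported in a given displaceable open set.
\end{itemize}

\subsection{The Tate complex}\label{sec:tate}

Let $p$ be an odd prime and $\F=\F_p$. Let $G$ and $G^{(p)}$ be non-degenerate. The group $\Z/p$ acts on loops by shifting time through the period of $G$. The corresponding Tate complex is
\[
\TC_d(G^{(p)})=\Big\{\sum_{i\geq i_0}\xi_i e_i\ :\ i_0\in\Z,\ \xi_i\in\CF_{d+i}(G^{(p)})\Big\}.
\]
Here $e_{2i}=u^i$ and $e_{2i+1}=u^i\theta$ are the usual generators of the Tate cohomology of $\Z/p$. The action of a series is $\sup_i\A(\xi_i)$, which is finite by Section~\ref{sec:floer}. Let $\Fil^j$ consist of the series with $\xi_i=0$ for $i<j$. The differential $\hat\partial$ is filtered and preserves each $\Fil^j$, and
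\begin{equation}\label{leading}
\hat\partial(\xi e_j)\equiv\pm(\partial\xi)e_j \mod \Fil^{j+1}.
\end{equation}
Changes of auxiliary data induce filtered continuation maps that preserve each $\Fil^j$. On $\Fil^j/\Fil^{j+1}$ these are ordinary continuation maps.

The equivariant pair-of-pants product $\mathcal P$ maps the Tate complex of $\CF(G)^{\otimes p}$ to $\TC(G^{(p)})$. It counts solutions on a cyclic $p$-fold cover of the cylinder with one branch point.

\begin{thm}[\cite{Se,ShZ,Sh,Su,AL}]\label{frob}
For every $a\in\R$, the formula $\Phi[\xi]=[\mathcal P(\xi^{\otimes p})]$ defines an injective linear map
\[
\Phi\colon\HF^{\leq a}_j(G)\longrightarrow\TF^{\leq pa}_{p(j-n)+n}(G^{(p)}).
\]
These maps commute with increasing $a$ and with changes of the auxiliary data.
\end{thm}

The weakly monotone case is treated in \cite{Su} and \cite[Section 5]{AL}; see also \cite{BSWX}. There the result is phrased over the valuation ring of the universal Novikov field: both the quasi-Frobenius map $\xi\mapsto\xi^{\otimes p}$ and $\mathcal P$ induce isomorphisms on Tate homology. That form implies ours, because extending scalars to the universal Novikov field is injective on each $\HF_j^{\leq a}(G)$.

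\section{Loop rotation in filtered Floer homology}\label{sec:rot}

\subsection{The rotation operator}

Let $K$ be one-periodic with $K^{(k)}$ non-degenerate. The time shift $(Sx)(t)=x(t+1)$ acts on capped orbits and preserves action and index. It identifies the Floer complex for given auxiliary data with the complex for the shifted data, the orientations being transported by the shift. Composing $S$ with a continuation map gives a filtered chain map
\[
\tau\colon\CF(K^{(k)})\to\CF(K^{(k)}),
\]
the \emph{loop rotation operator} of \cite{PS}. Its action-preserving part is the signed permutation $S$, and $S^k=1$. The map $\tau^k$ is a composition of continuation maps. So $\tau^k=1$ on all filtered homology groups.

Now let $k=qp$, and apply Section~\ref{sec:tate} to $G=K^{(q)}$. The shift by one commutes with the $\Z/p$-action, which is the shift by $q$. It therefore carries equivariant auxiliary data to equivariant auxiliary data. Composing with a continuation map, we get a filtered chain map $\hat\tau$ on $\TC(K^{(qp)})$. It preserves each $\Fil^j$ and acts on $\Fil^j/\Fil^{j+1}$ as a loop rotation operator.

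\begin{lemma}\label{commute}
We have $\Phi\tau=\hat\tau\Phi$ on $\HF^{\leq a}(K^{(q)})$.
\end{lemma}

\begin{proof}
Shift time by one on the base cylinder $\R\times S^1_q$ and on all ends of its branched cover. The equation is preserved because $K$ is one-periodic. This identifies the moduli spaces defining $\mathcal P$ with those defining a product $\mathcal P'$, for shifted auxiliary data and a shifted branch point. Hence $S\mathcal P=\mathcal P'S^{\otimes p}$.

The shifts by $\rho\in[0,1]$ connect the two branched covers, together with the parametrizations of their ends. On every cover in this family the Hamiltonian term is the pull-back of $K_t\,dt$, so it has no curvature. Moving the branch point is therefore a change of auxiliary data like any other, and $\mathcal P$ and $\mathcal P'$ induce the same map on filtered homology, up to continuation. Evaluating on $\xi^{\otimes p}$ gives the claim.
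\end{proof}

\subsection{An energy estimate independent of the period}

Rotating a $k$-periodic loop gradually through one unit of time can change its action by an amount of order $k$. We avoid this loss by rotating on an arc of $S^1_k$ and letting the arc grow. Only the two ends of the arc then contribute.

\begin{prop}\label{rotation}
There is a universal constant $C_0$ with the following property. Let $K$ be one-periodic with $K^{(k)}$ non-degenerate, and let $\xi\in\CF_j(K^{(k)})$ be a cycle over any field. Then $\tau\xi-\xi=\partial\eta$ for some $\eta\in\CF_{j+1}(K^{(k)})$ with
\[
\A(\eta)\leq\A(\xi)+C_0\max|K|+1 .
\]
\end{prop}

\begin{proof}
Let $Z=\R\times S^1_k$, with coordinates $(s,t)$. Consider a complex structure on $Z$ and a one-form $\kappa$ on $Z$ with values in $C^\infty(M)$. For large $|s|$ we require the complex structure to be standard and $\kappa=K_t\,dt$. Let $R_\kappa$ be the curvature of $\kappa$, that is, $d\kappa$ plus a Poisson bracket term. Suppose that $v$ solves
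\begin{equation}\label{CR}
(dv-X_\kappa)^{0,1}=0
\end{equation}
with input $\bar x$ and output $\bar y$. The energy identity \cite[Section 8.1]{MS} gives
\begin{equation}\label{energy}
\A(\bar y)\leq\A(\bar x)+\int_Z\max_M|R_\kappa| .
\end{equation}

We construct a family of such forms by pulling back one form on $\C$. Write points of $\C$ as $re^{2\pi i\vartheta}$ with $\vartheta\in\R/\Z$. Fix a smooth function $\chi(r)$ that equals $0$ near $r=0$ and $1$ for $r\geq1/2$. Put
\[
\kappa_\C=\chi(r)K_\vartheta\,d\vartheta .
\]
This is well defined because $K$ is one-periodic. For any smooth $f\colon Z\to\C$, the two components of $f^*\kappa_\C$ at a point of $Z$ are multiples of the same function on $M$. So the bracket term vanishes and
\begin{equation}\label{curv}
R_{f^*\kappa_\C}=f^*\big(\chi'(r)K_\vartheta\,dr\wedge d\vartheta\big).
\end{equation}

Fix a smooth non-decreasing function $b$ with $b=0$ on $(-\infty,0]$ and $b=1$ on $[1,\infty)$. For $\rho\in[0,1]$ define $\ell_\rho\colon S^1_k\to[0,1]$ by
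\[
\ell_\rho(t)=\sum_{\nu\in\Z}\big(b(t+\nu k)-b(t+\nu k-\rho k)\big).
\]
This is the convolution of $b'$ with the indicator function of the arc $[0,\rho k]$. We have $\ell_0=0$, $\ell_1=1$ and $|\ell_\rho'|\leq2\max b'$. Outside two arcs of length one, $\ell_\rho$ takes only the values $0$ and $1$. Set
\[
f_\rho(s,t)=e^{2\pi it}\Big(1-\ell_\rho(t)+\ell_\rho(t)e^{2\pi ib(s)}\Big),\qquad \kappa_\rho=f_\rho^*\kappa_\C .
\]
For $s\notin[0,1]$ we have $f_\rho=e^{2\pi it}$, and hence $\kappa_\rho=K_t\,dt$. Moreover, $|f_\rho|=1$ outside a set of area at most two, and $|df_\rho|$ is bounded by a universal constant. By \eqref{curv},
\[
\int_Z\max_M|R_{\kappa_\rho}|\leq C_0\max|K|,
\]
where $C_0$ depends only on $\chi$ and $b$.

Give $Z$ the pull-back of the standard complex structure by $\Psi_\rho(s,t)=(s,t+\rho b(s))$. This structure is standard for $s\notin[0,1]$. For $\rho=0$, equation \eqref{CR} with $s$-independent auxiliary data is the Floer equation, and its rigid solutions define the identity map. For $\rho=1$ we have $f_1=e^{2\pi i(t+b(s))}$, so $\kappa_1=\Psi_1^*(K_t\,dt)$. The solutions are then the maps $w\circ\Psi_1$, where $w$ solves the Floer equation of $K^{(k)}$ with $s$-dependent auxiliary data. If $w$ runs from $\bar x$ to $\bar y$, then $w\circ\Psi_1$ runs from $\bar x$ to $S\bar y$. Thus for $\rho=1$ the auxiliary data can be chosen so that the resulting chain map is $\tau$.

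Make the parametrized moduli spaces regular by a perturbation that changes the curvature integral by less than one. Counting their rigid elements gives a chain homotopy $h$ with $\tau-1=\partial h+h\partial$. By \eqref{energy}, $h$ increases the action by at most $C_0\max|K|+1$. Take $\eta=h\xi$.
\end{proof}

\subsection{Classes moved by the rotation}

Let $p\nmid q$ and use coefficients in $\F_p$. The \emph{twisted part} of a filtered homology group of $K^{(q)}$ is the kernel of $N=1+\tau+\dots+\tau^{q-1}$. It is the image of the idempotent $1-N/q$, and it is a complement to the $\tau$-invariant classes. In particular, the twisted parts inherit the long exact sequences of filtered homology.

The element $\tau-1$ is invertible in the finite ring $\F_p[\tau]/(N)$, because $N\equiv q$ modulo $\tau-1$. So there is an integer $r\geq1$ with
\begin{equation}\label{order}
(\tau-1)^r=1\quad\text{on the twisted part.}
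\end{equation}

\begin{lemma}\label{twisted}
Let $H$ and $q$ be as in Theorem~\ref{ladder}, and put $\beta=\hbar(H,q)/4$. For every prime $p\nmid q$ and every sufficiently small perturbation $K$, there are $a\in\R$ and a homogeneous twisted class $\alpha\in\HF^{\leq a}(K^{(q)})$ whose image in $\HF^{\leq a+\beta}(K^{(q)})$ is non-zero.
\end{lemma}

\begin{proof}
Denote twisted parts by $V$, and suppose that $V^{\leq a}\to V^{\leq a+\beta}$ vanishes for all $a$. We claim that every map
\begin{equation}\label{window}
V^{(a,b]}\longrightarrow V^{(a+2\beta,\,b+2\beta]}
\end{equation}
then vanishes. Indeed, the boundary of a class in $V^{(a,b]}$ dies in $V^{\leq a+\beta}$. So the image of the class in $V^{(a+\beta,b+\beta]}$ lifts to $V^{\leq b+\beta}$, and this lift dies in $V^{\leq b+2\beta}$.

Let $\bar y$ be the essential non-fixed orbit with some capping, and let $A=\A(\bar y)$. Let $W$ be the sum of the local complexes of the distinct time shifts of $\bar y$. For a small perturbation, the generators of $W$ have action in $(A-\beta,A+\beta)$. The intervals $(A-3\beta,A+\beta]$ and $(A-\beta,A+3\beta]$ have length $\hbar$. By Lemma~\ref{crossing}, $W$ is a $\tau$-invariant direct summand of the complexes of both intervals. The natural map between these complexes is the identity on $W$.

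On the homology of $W$, the operator $\tau$ sends the non-zero summand $\HFl(\bar y;\F_p)$ to the summand of $S\bar y$. This is a different summand because $y$ is non-fixed. So $\tau\neq1$ there, and the homology of $W$ has a non-zero twisted part. This contradicts the vanishing of \eqref{window}.
\end{proof}

\section{Proof of Theorem~\ref{ladder}}\label{sec:ladder}

\subsection{Outline of the proof}

The map $\Phi$ turns the class of Lemma~\ref{twisted} into a Tate class that survives over an action interval of length $p\beta$. We kill this class one coefficient at a time, using Proposition~\ref{rotation}. Each step raises the index by one and the action by at most a constant. So the action has to rise at linearly many steps, and each rise is carried by an orbit.

We fix the constants
\[
C=C_0(\max|H|+1)+1,\qquad D=(2n+3)C,\qquad \beta=\hbar(H,q)/4 .
\]
None of them depends on $p$. Given an odd prime $p\nmid q$, choose a perturbation $K$ with $|K-H|\leq1$ so small that Lemma~\ref{twisted} applies and \eqref{close} holds for $k=qp$ and $\eps=1$. Let $a$ and $\alpha$ be given by that lemma. By Theorem~\ref{frob},
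\begin{equation}\label{survive}
\Phi\alpha\neq0\quad\text{in }\TF^{\leq pa+p\beta}(K^{(qp)}).
\end{equation}

\subsection{Killing the Tate class}

Let $\xi^0$ be a cycle of action at most $pa$ that represents $\Phi\alpha$, and let $d$ be its degree. The product $\mathcal P$ involves no negative powers of $u$, so we can take $\xi^0\in\Fil^0$. Put $a_0=pa$. We construct numbers $a_0\leq a_1\leq\cdots$ and cycles $\xi^j\in\Fil^j$ of degree $d$ with $\A(\xi^j)\leq a_j$.

Suppose that $\xi^j$ and $a_j$ are given. By \eqref{leading}, the coefficient $\zeta$ of $e_j$ in $\xi^j$ is a cycle in $\CF_{d+j}(K^{(qp)})$. The coefficient of $e_j$ in $(\hat\tau-1)\xi^j$ is $(\tau-1)\zeta$. Proposition~\ref{rotation} gives a chain $\eta_j\in\CF_{d+j+1}(K^{(qp)})$ with $\A(\eta_j)\leq a_j+C$ such that
\begin{equation}\label{step}
\xi^{j+1}:=(\hat\tau-1)\xi^j-\hat\partial(\eta_je_j)\ \in\ \Fil^{j+1}.
\end{equation}
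Set $a_{j+1}=\max\{a_j,\A(\eta_j)\}$. Then $\xi^{j+1}$ is a cycle of action at most $a_{j+1}$, and
\begin{equation}\label{increments}
0\leq a_{j+1}-a_j\leq C .
\end{equation}

\begin{lemma}\label{rise}
We have $a_j>pa+p\beta$ for some $j$.
\end{lemma}

\begin{proof}
Suppose that $a_j\leq pa+p\beta$ for all $j$. By \eqref{order} and Lemma~\ref{commute}, there is a chain $\nu$ of action at most $pa$ with
\begin{equation}\label{periodic}
(\hat\tau-1)^r\xi^0=\xi^0+\hat\partial\nu .
\end{equation}
Choose $i_0\leq0$ with $\nu\in\Fil^{i_0}$. Let $E$ be the space of chains of degree $d+1$ in $\Fil^{i_0}$ whose action is at most $pa+p\beta$. This space is $\hat\tau$-invariant, and it contains $\nu$ and all $\eta_je_j$. By \eqref{step} we have $\xi^j-(\hat\tau-1)^j\xi^0\in\hat\partial E$ for all $j$. By \eqref{periodic} we have $(\hat\tau-1)^j\xi^0-\xi^0\in\hat\partial E$ whenever $r$ divides $j$. For such $j$ we can therefore write
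\[
\xi^0=\xi^j+\hat\partial\nu_j\qquad\text{with }\nu_j\in E .
\]

If $c_1=0$ on $\pi_2(M)$, then $\Fil^j$ vanishes in degree $d$ for large $j$. Hence $\xi^0\in\hat\partial E$. If $\omega=\lambda c_1$, then each $\CF_i(K^{(qp)})$ is a finite set. So a subsequence of the $\nu_j$ converges, coefficient by coefficient, to some $\nu_\infty\in E$. Each coefficient of $\hat\partial\nu_j$ depends on finitely many coefficients of $\nu_j$, and $\xi^j\in\Fil^j$. It follows that $\xi^0=\hat\partial\nu_\infty$. In both cases we contradict \eqref{survive}.
\end{proof}

\subsection{The orbits}

Let $L=\lfloor p\beta/D\rfloor$. For $0\leq l\leq L$, let $j(l)$ be the smallest $j\geq0$ with $a_{j+1}>pa+lD$. It exists by Lemma~\ref{rise}. Since $a_{j(l)}\leq pa+lD$, we have $a_{j(l)+1}=\A(\eta_{j(l)})$. Let $\bar z_l$ be a capped orbit of largest action in $\eta_{j(l)}$. Then
\[
pa+lD<\A(\bar z_l)=a_{j(l)+1}\leq pa+lD+C,\qquad \mu(\bar z_l)=d+j(l)+1 .
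\]
It follows that
\[
(2n+2)C=D-C<\A(\bar z_{l+1})-\A(\bar z_l)<D+C .
\]
By \eqref{increments}, this forces $j(l+1)-j(l)>2n+2$. As $|\mu-\Delta|\leq n$, we get $\Delta(\bar z_{l+1})-\Delta(\bar z_l)>2$.

Let $\bar x_l$ be a capped $qp$-periodic orbit of $H$ close to $\bar z_l$, as in \eqref{close}. Replacing each $\bar z_l$ by $\bar x_l$ changes the differences above by less than one. This proves Theorem~\ref{ladder} with $\delta=\beta/D$ and $B=D+C+1$. \qed

\section{Proof of Theorem~\ref{exist}}\label{sec:exist}

All coefficients in this section are rational.

\subsection{Strict subadditivity}

For rational manifolds and maps without symplectically degenerate maxima, an inequality of the following type is proved in \cite{GG19}. Our proof combines a deformation with constant action spectrum, as in \cite{Os}, with the rewriting of a power as a product of conjugates, as in \cite{EP}.

\begin{lemma}\label{strict}
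If $G$ has finitely many one-periodic orbits, then there are constants $\gamma>0$ and $e$ such that $c(G^{(m)})\leq m\,(c(G)-\gamma)+e$ for all $m\geq1$.
\end{lemma}

\begin{proof}
The initial points of the orbits form a finite set, so they have a displaceable neighborhood $U$. Choose a function $g$ on $M$ that vanishes near these points and satisfies $\supp(1-g)\subset U$. Write $K\#(sg)$ for the Hamiltonian $K_t+s\,g\circ(\varphi_K^t)^{-1}$, which generates $\varphi_K^t\varphi_g^{st}$.

By compactness there is a $\gamma>0$ such that, for all $s\in[0,\gamma]$ and all small perturbations $K$ of $G$, no one-periodic orbit of $K\#(sg)$ starts in $\supp g$. These Hamiltonians are then non-degenerate, and they have the same capped orbits and actions as $K$. By (S1) and (S3), the function $s\mapsto c(K\#(sg))$ is continuous with values in a countable set. Hence it is constant. Letting $K\to G$, we obtain $c(G\#(\gamma g))=c(G)$.

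Let $\phi,\psi\in\widetilde{\mathrm{Ham}}(M)\times\R$ be the elements given by $G$ and $\gamma g$. We have just shown that $c(\phi\psi)=c(\phi)$. The identity
\[
\phi^m=\Big(\prod_{j=0}^{m-1}\psi^{-j}(\phi\psi)\psi^{j}\Big)\psi^{-m}
\]
and (S2) give $c(\phi^m)\leq m\,c(\phi)+c(\psi^{-m})$. Finally, $c(\psi^{-m})=c\big(m\gamma(1-g)\big)-m\gamma\leq e-m\gamma$ by (S1) and (S4).
\end{proof}

After rescaling time, the lemma applies to $G=H^{(k)}$ whenever $H$ has finitely many $k$-periodic orbits.

\subsection{Reduction to local homology}

\begin{lemma}\label{reduce}
Assume that $H$ has finitely many $k$-periodic orbits. Let $0<\eps<\hbar(H,k)/4$, and let $K$ be a sufficiently small perturbation.
\begin{enumerate}
\item[(i)] The class $[M]$ is represented by a cycle $\sigma$ with $\A(\sigma)\leq c(K^{(k)})+2\eps$ such that every orbit of largest action in $\sigma$ is close to a capped orbit $\bar x$ with $\HFl_n(\bar x)\neq0$.
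\item[(ii)] If $\HFl_{n+1}(\bar x)=0$ for all capped $k$-periodic orbits $\bar x$, then every boundary $\xi\in\CF_n(K^{(k)})$ equals $\partial w$ for some $w$ with $\A(w)\leq\A(\xi)+\eps$.
\end{enumerate}
\end{lemma}

\begin{proof}
In each local complex choose a projection $\pi$ onto a space of representatives of the local homology, and a map $h$ with $\partial_0h+h\partial_0=1-\pi$. Make these choices invariant under recapping. By \eqref{close}, $\pi$ and $h$ increase the action by at most $\eps$. For every chain $w$ we have
\begin{equation}\label{htpy}
w-\partial hw=\pi w+h\partial w-(\partial_1h+h\partial_1)w ,
\end{equation}
and the last term has action at most $\A(w)+\eps-\hbar$.

For (i), take a cycle $w$ representing $[M]$ with $\A(w)\leq c(K^{(k)})+\eps$, and put $\sigma=w-\partial hw$. By \eqref{htpy}, $\sigma$ agrees with $\pi w$ up to terms of action less than $c(K^{(k)})$. Since $\A(\sigma)\geq c(K^{(k)})$, the orbits of largest action in $\sigma$ occur in $\pi w$.

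For (ii), we may assume $\xi\neq0$. Start with any $w$ such that $\partial w=\xi$. Then $\pi w=0$. So $w-\partial hw$ has the same boundary, and its action is at most $\max\{\A(\xi)+\eps,\ \A(w)-\hbar/2\}$. Repeat this step finitely many times.
\end{proof}

\subsection{Existence of an essential non-fixed orbit}

Assume that $H$ has finitely many $km$-periodic orbits, and hence finitely many $k$-periodic ones. Suppose, for a contradiction, that every essential orbit of period $k$ or $km$ starts at a fixed point of $\varphi$. We may take $k$ and $m$ prime to $o_1$. Then all these orbits are iterates of the finitely many one-periodic orbits.

\smallskip
\emph{Case 1: $\omega=\lambda c_1$ with $\lambda\leq0$.} We argue as in \cite{GG19}. The augmented action $\tilde\A=\A-\frac\lambda2\Delta$ is independent of the capping and homogeneous under iteration. Only finitely many capped $k$-periodic orbits have $0\leq\Delta\leq2n$. So Lemma~\ref{reduce}(i), with $\eps\to0$ and $K\to H$, gives $c(H^{(k)})=\A(\bar x)$ for an essential $\bar x$ with $0\leq\Delta(\bar x)\leq2n$. Write $x=x_0^k$. Then
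\[
k\tilde\A(x_0)+\lambda n\leq c(H^{(k)})\leq k\tilde\A(x_0).
\]
By (S1) and (S2), the sequence $c(H^{(j)})/j$ has a finite limit $\hat c$. The function $\tilde\A$ takes finitely many values on one-periodic orbits, so for large $k$ we must have $\tilde\A(x_0)=\hat c$. Thus $c(H^{(k)})\leq k\hat c$. But Lemma~\ref{strict}, applied to $H^{(k)}$, gives $k\hat c\leq c(H^{(k)})-\gamma$. This is a contradiction.

\smallskip
\emph{Case 2: $c_1=0$ on $\pi_2(M)$.} Take $k$ so large that $k|\Delta(x_0)|>2n+1$ for every one-periodic orbit $x_0$ with $\Delta(x_0)\neq0$. Then an orbit of period $k$ or $km$ with $\HFl_n\neq0$ has mean index zero, and no orbit of these periods has $\HFl_{n+1}\neq0$. By Lemma~\ref{strict}, $c(H^{(km)})<m\,c(H^{(k)})$ once $m$ is large.

Choose $\eps<1$ and a perturbation $K$ such that \eqref{close} and Lemma~\ref{reduce} hold for both periods, and
\begin{equation}\label{drop}
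c(K^{(km)})<m\,c(K^{(k)}).
\end{equation}
Let $\sigma\in\CF_n(K^{(k)})$ be the cycle from Lemma~\ref{reduce}(i), and let $\bar z$ be an orbit of largest action in it. Then $\bar z$ is close to a capped orbit $\bar x$ with $\Delta(\bar x)=0$. All generators of the local complex of $\bar x^m$ have mean index less than one, and hence index at most $n$. In particular $\mu(\bar z^m)\leq n$, so equality holds in \eqref{indexineq}.

Let $\sigma^m$ be the $m$-fold product of $\sigma$. It represents $[M]$ and has action at most $m\A(\bar z)$. Only curves of zero energy contribute to the coefficient of $\bar z^m$ in $\sigma^m$, and all their inputs must equal $\bar z$. By Section~\ref{sec:spec}, this coefficient is, up to sign, the $m$th power of the coefficient of $\bar z$ in $\sigma$. So it is non-zero.

Since $\A(\bar z)\geq c(K^{(k)})$, inequality \eqref{drop} shows that $[M]$ is also represented by a cycle $\sigma'$ with $\A(\sigma')<\A(\bar z^m)$. By Lemma~\ref{reduce}(ii), $\sigma^m-\sigma'=\partial w$ with $\A(w)\leq\A(\bar z^m)+\eps$. The orbit $\bar z^m$ occurs in $\partial w$, and for reasons of action it does not occur in $\partial_1w$. So it occurs in $\partial_0w$. Then the local complex of $\bar x^m$ has a generator of index $n+1$, which we have excluded. This proves Theorem~\ref{exist}. \qed

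\section{Proof of Theorem~\ref{nolog}}\label{sec:nolog}

We treat $s>0$. For $s<0$, use the part of the complex below the degree $j$ chosen in the proof instead of the part above it.

Let $\chi(t)$ be the sum of $\ind(x)$ over the $d$-periodic orbits with $\Delta(x)>t$. This step function jumps at $s$. So it is a non-zero constant on some compact interval $I\subset(0,\infty)$ of positive length that contains no mean index of a $d$-periodic orbit. Let $m$ be large and prime to $2o_d$. We claim that for every integer $j\in mI$ there is a $dm$-periodic orbit whose mean index is within $n$ of $j$.

Suppose not. Then $\CF_j(K^{(dm)})=0$ for a small perturbation $K$. So the part of the rational Floer complex in degrees greater than $j$ is a direct summand. It is acyclic, since $j>n$. Hence the alternating trace of $\tau^d$ on this summand, taken over the Novikov field, is zero.

We compute the constant term of this trace. It comes from the action-preserving part $S^d$ of $\tau^d$. Only the orbits fixed by $S^d$ contribute, and these are the iterates $z^m$ of the $d$-periodic orbits $z$ of $K$. The sign of $S^d$ on such a generator is $+1$, because $m$ is odd and $S^{dm}=1$. Also because $m$ is odd,
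\[
(-1)^{\mu(z^m)}=(-1)^{\mu(z)}=(-1)^n\ind(z).
\]
If $z$ is close to the orbit $x$ of $H$, then $|\mu(z^m)-m\Delta(x)|\leq n+1$. So, for large $m$, we have $\mu(z^m)>j$ exactly when $\Delta(x)>j/m$. The indices $\ind(z)$ of the orbits close to $x$ add up to $\ind(x)$. The constant term is therefore $(-1)^n\chi(j/m)\neq0$. This contradiction proves the claim.

Two $dm$-periodic orbits with different mean indices are geometrically distinct. So there is a $\delta>0$ such that, for all large $m$ prime to $2o_d$, there are at least $\delta m$ geometrically distinct $dm$-periodic orbits. For a geometric orbit $O$, let $k(O)$ be the least $k$ for which it is a contractible $k$-periodic orbit. It is counted for at most $T/k(O)$ values of $m\leq T/d$. Summing over these $m$, we find a $\delta'>0$ such that
\[
\sum_{k(O)\leq T}\frac1{k(O)}\geq\delta'T\qquad\text{for all large }T .
\]
The left-hand side equals $P(T)/T+\int_1^TP(t)\,t^{-2}\,dt$. This would be $o(T)$ if $P(T)=o(T^2)$, and the theorem follows. \qed

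\end{document}
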